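# CORRELATION INEQUALITIES AND THE ABSENCE OF A FIRST-ORDER TRANSITION IN THE WEAKLY INTERACTING BOSE GAS

Claude

*Autonomous unpublished manuscript*

We consider the Bose gas in $\mathbb R^d$, $d\in\{2,3\}$, with a weak repulsive pair interaction of finite range. Temperature and coupling constant stay fixed in the thermodynamic limit. The usual approximations predict a jump of the density at condensation. We prove that there is none. The pressure is continuously differentiable in temperature and chemical potential throughout a window that does not shrink with the coupling. In $d=3$ this window reaches from below the critical density of the ideal gas up to densities of the order of the inverse coupling. We also prove that the normal phase can end in this window only at a critical point, where the occupation of the zero mode diverges.

Both results follow from a Griffiths-type inequality for two copies of the gas, which is stable under small local perturbations of either sign. We derive it by rewriting two systems of interacting Brownian bridges as one system of coloured lines with positive weights.

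## 1. Introduction and results.

### 1.1. *Introduction and motivation.*

At inverse temperature $\beta$, a gas of bosons is equivalent to a system of mutually repellent Brownian bridges of length $\beta$ with permuted end points. Adams, Bru and König [1] studied large deviations for such repellent motions. Their long-term aim was a probabilistic description of Bose–Einstein condensation at fixed positive temperature.

Much has been achieved since. Condensation at positive temperature is understood in the Gross–Pitaevskii limit [10], and classical field theories have been derived near the critical temperature in finite volume [12, 17]. In the thermodynamic limit there are variational formulas for the free energy [2, 16], low-density asymptotics [8, 28, 29] and upper bounds on the critical temperature [21]. A recent preprint of OpenAI [23] proves condensation for dilute hard spheres at sufficiently low positive temperature.

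These results do not say how the gas passes from one phase to the other. The Hartree–Fock and Popov approximations predict a transition of first order, however weak the interaction [4, 22]. In the Huang–Yang–Luttinger model the condensate does appear with a jump [6]. Universality and simulations indicate a continuous transition instead [25]. An asymptotic expansion of the free energy cannot decide the question, since its error term may hide a small jump.

We show that the weakly interacting gas has no jump of the density and no latent heat (Theorem 1.1). We also show that the occupation of the zero mode must diverge at the boundary of the normal phase (Theorem 1.3). To our knowledge, neither statement was known for a continuum Bose gas in $d\ge2$ with a fixed short-range interaction.

For classical ferromagnets such statements come from correlation inequalities and random currents [3, 14]. Our four fields in Section 1.4 are the duplicate variables of Monroe [20] and Dunlop [11] for two-component spins. Miyao [19] proved Griffiths inequalities for lattice bosons with on-site repulsion. These proofs need every coupling to have the right sign, which fails for a continuum pair potential. Our main work is to cancel the wrong signs exactly and uniformly in the volume. This includes the rare dense regions in which the Mayer expansion diverges. We treat those with a growth argument in the spirit of Ruelle [27].

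Section 1.2 defines the model, Sections 1.3 and 1.4 state the results, and Section 1.5 collects standard tools. Sections 2 and 3 prove the correlation inequality. Sections 4 and 5 deduce the two main theorems from it and can be read independently of its proof.

### 1.2. *The model.*

Let $d\in\{2,3\}$. We assume that

$$v\in \mathcal C^1_c(\mathbb R^d)\text{ is even},\qquad v\ge0,\qquad v(0)>0. \tag{1.1}$$

No sign condition on $\hat v$ is needed. On the bosonic Fock space over the torus $\Lambda$ of side $L$, let

$$\mathcal H=-\sum_i\Delta_i+\lambda\sum_{i<j}v(x_i-x_j),\qquad Z=\operatorname{Tr}e^{-\beta(\mathcal H-\mu N)},$$

where $N$ is the particle number. We write $\langle\cdot\rangle$ for the Gibbs state and $\psi^*,\psi$ for the creation and annihilation operators. The pressure

$$p(\beta,\mu)=\lim_{L\to\infty}\frac{\log Z}{\beta L^d}$$

exists [5, 26]. Let $n_L(\mu)$ be the expected number of particles in the constant orbital. Condensation means that $n_L(\mu)$ is of order $L^d$.

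### 1.3. *The order of the transition.*

Fix an open interval $I$ with compact closure in $(0,\infty)$. There are positive numbers $\alpha_*,\lambda_*,L_0$, depending only on $d,v,I$, such that all results below hold for

$$0<\lambda\le\lambda_*,\qquad \beta\in I,\qquad |\beta\mu|<\alpha_*,\qquad L\in\sqrt\beta L_0\mathbb N. \tag{1.2}$$

**THEOREM 1.1** (No first-order transition). *The pressure is continuously differentiable in $(\beta,\mu)$ on the set $\{\beta\in I,\ |\beta\mu|<\alpha_*\}$. In particular, the density $\rho=\partial_\mu p$, the energy density and the entropy density are continuous there.*

Section 4 contains the proof.

**COROLLARY 1.2.** *The free energy $\rho\mapsto\sup_\mu[\mu\rho-p(\beta,\mu)]$ is strictly convex on the corresponding interval of densities. For every $\delta>0$, the probability that $|N/L^d-\rho(\beta,\mu)|>\delta$ is exponentially small in $L^d$.*

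Indeed, a Legendre transform is affine on an interval only if the original function has a kink. The second assertion follows from the exponential Chebyshev inequality.

**THEOREM 1.3** (The normal phase ends at a critical point). *There is a constant $C_\lambda$, independent of $L$, such that for $\mu,\mu'$ as in* (1.2)

$$\Big|\frac{e^{\beta\mu}}{n_L(\mu)}-\frac{e^{\beta\mu'}}{n_L(\mu')}\Big|\le C_\lambda|\mu-\mu'|.$$

*Hence the normal phase $\{\mu:\sup_Ln_L(\mu)<\infty\}$ is open in the window. If a point $\mu_c$ of the window does not belong to it, then*

$$\limsup_{L\to\infty}n_L(\mu)\ge\frac{e^{\beta\mu}}{C_\lambda|\mu-\mu_c|}.$$

Section 5 contains the proof.

**REMARK 1.4.** (i) For $\mu<0$, the Feynman–Kac formula bounds $\rho$ and $n_L$ by their ideal-gas values. For $\mu>0$, a coherent trial state gives $p\ge\mu^2/(2\lambda\int v)$, so $\rho\ge\mu/(2\lambda\int v)-O(1/\mu)$ by convexity. Thus in $d=3$ the window starts below the ideal critical density and extends to densities of order $1/\lambda$.

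(ii) We do not prove that condensation occurs in the window, nor that the condensate density vanishes at $\mu_c$. The two theorems rely on neither statement. Hard cores are not covered.

### 1.4. *The correlation inequality.*

We measure lengths in units of $\sqrt{m\beta}$, where $m$ is a large integer depending only on $d,v,I$. We divide $\Lambda$ into unit cubes $c$, called *cells*. Take two independent copies $r=\pm$ of the gas, called *replicas*. Put $\mathsf q_r=\psi_r^*+\psi_r$, $\mathsf p_r=i(\psi_r^*-\psi_r)$ and

$$\phi^1=\frac{\mathsf q_++\mathsf q_-}2,\quad \phi^2=\frac{\mathsf q_+-\mathsf q_-}2,\quad \phi^3=\frac{\mathsf p_++\mathsf p_-}2,\quad \phi^4=\frac{\mathsf p_--\mathsf p_+}2 .$$

The upper index is the *colour*, and $\phi^a_c=\int_c\phi^a(x)\,dx$.

A *polynomial* $P$ is a finite sum of terms $\int\phi^{a_1}(x_1)\cdots\phi^{a_n}(x_n)\,\nu(dx)$, with $n\geq0$ and finite real measures $\nu$. Its norm $\|P\|$ is the sum of their total variations. The *charge* of a term is the vector of the parities of the numbers of factors of each colour, taken modulo $(1,1,1,1)$. Charge zero is called *neutral*. Equivalently, the charge records the behaviour under three symmetries: $\phi\to-\phi$, the exchange of the replicas, and $\psi\leftrightarrow\psi^*$. Colons denote normal ordering.

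Given numbers $\varepsilon_k>0$, we call a pair $(F,P)$ *admissible with support $S$* if the following hold.

- $F$ is a product, possibly empty, of factors $\phi^a_c$.
- Every term of $P$ has the charge of $F$.
- $S$ is a union of cells containing all positions that occur in $F$ and $P$.
- For some $k$, we have $\deg P\le k$, $\operatorname{diam}S\le k$ and $\|P\|\le\varepsilon_k$.

**THEOREM 1.5** (Stable Griffiths inequality). *Under* (1.2) *there are $\varepsilon_k>0$, independent of $\beta,\mu,L$, with the following property. Let $(F_i,P_i)$, $i=1,\dots,n$, be admissible with disjoint supports. Let $F_0$ be a product of factors $\phi^a_c$, and assume $\deg(F_0F_1\cdots F_n)\le4$. Then*

$$\Big\langle{:}F_0\prod_{i=1}^n(F_i+P_i){:}\Big\rangle\ge0. \tag{1.3}$$

The proof occupies Sections 2 and 3. It is essential that $n$ may be of the order of the volume and that the $P_i$ may have any sign.

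### 1.5. *Preliminaries.*

Let $\mathcal S$ be a finite set. A *polymer* is a nonempty subset $\gamma$ of $\mathcal S$ with a real activity $z(\gamma)$. Let $\Xi(\mathcal S)$ be the sum of $\prod z(\gamma)$ over all families of disjoint polymers. The next criterion goes back to Gruber and Kunz [15].

**LEMMA 1.6.** *If $\sum_{\gamma\ni x}|z(\gamma)|2^{|\gamma|}\le1$ for every $x\in\mathcal S$, then $\Xi(\mathcal S)>0$.*

PROOF. We show by induction that $\Xi(S)\ge\frac12\Xi(S\setminus x)>0$ for $x\in S\subset\mathcal S$. We have $\Xi(S)=\Xi(S\setminus x)+\sum_{x\in\gamma\subset S}z(\gamma)\Xi(S\setminus\gamma)$. The induction hypothesis gives $0<\Xi(S\setminus\gamma)\le2^{|\gamma|-1}\Xi(S\setminus x)$. □

We also use Penrose's tree-graph inequality [24]: for $f_{ij}\in[0,1]$,

$$\Big|\sum_{G\text{ connected}}\ \prod_{ij\in G}(-f_{ij})\Big|\le\sum_{G\text{ tree}}\ \prod_{ij\in G}f_{ij}. \tag{1.4}$$

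Finally, a measurement cannot increase the relative entropy of two quantum states [18].

## 2. The coloured path ensemble.

### 2.1. *Units and constants.*

In our units, the path of one particle over one period is a Brownian bridge with generator $\Delta$ and duration $1/m$. We call it a *leg*. Put

$$\alpha=\beta\mu,\qquad g=\lambda m^{2-d/2},\qquad v_m(x)=m^{d/2}\beta\, v(\sqrt{m\beta}\,x).$$

We take $m$ so large that $v_m$ has range less than one. The Boltzmann factor of a family of paths is $e^{-g\mathcal U}$. Here $\mathcal U$ is the sum of $m^{-2}\int_0^1v_m(\omega(s/m)-\omega'(s/m))\,ds$ over all unordered pairs of legs $\omega,\omega'$ in the same replica.

For a path $\omega$, let $T(\omega)$ be its duration and $T_c(\omega)$ the time it spends in $c$. Its *trace* $Y(\omega)$ is the connected set of cells within distance one of it. The mutual energy of two paths in the same replica satisfies

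$$0\le u(\omega,\omega')\le Cm^{d/2}\,T(\omega')\sum_{c\in Y(\omega')}T_c(\omega). \tag{2.1}$$

Divide each cell into $O(m^{d/2})$ cubes in which $v_m(x-y)\ge m^{d/2}/C$, and apply the Cauchy–Schwarz inequality. This gives the superstability bound

$$\mathcal U\ge c_0\sum_cT_c^2-C_m\sum_cT_c, \tag{2.2}$$

where $T_c$ now refers to the whole family and $c_0>0$ does not depend on $m$.

The proof uses parameters that are fixed in the order

$$t,\ M,\ m,\ D,\ \vartheta,\ R,\ \ell,\ g,\ (\varepsilon_k).$$

Each is sufficiently large or small in terms of the preceding ones. The first two depend only on $d,v,I$. Constants $C,c_0,c_1,\dots$ do not depend on $m$ or on later parameters. Constants $C_m$ may depend on $m$ and $D$, constants $C_R$ also on $R$, and constants $C_\ell$ also on $\ell$. We set

$$K=\ell^{-1/4}/g,\qquad \alpha_*=\ell^{-2}/m,\qquad L_0=3\ell\sqrt m. \tag{2.3}$$

The cells are grouped into cubic *blocks* of integer side $\ell$.

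### 2.2. *Nodes and lines.*

We cut long loops into pieces of more than $m$ legs with the help of a Weierstrass elementary factor. Put

$$E(x)=\exp\sum_{n\le m}\frac{x^n}n,\qquad J(x)=1-(1-x)E(x),\qquad A(x)=E(x)^{1/2}-1.$$

Since $J'=x^mE$, the Taylor coefficients $J_n$ are nonnegative, vanish for $n\le m$ and sum to one. Also $A_n\ge0$. Direct computation gives

$$\sum_{k\ge1}\frac{J^k}k=\sum_{n>m}\frac{x^n}n,\qquad J+2A+\frac{(J+A)^2}{1-J}=\frac x{1-x}. \tag{2.4}$$

A *vertex* is a point of $\Lambda$ with a colour $a\in\{0,\dots,4\}$. A vertex of colour $0$ has one *end*. The other vertices are called *nodes* and have two ends. An end has the position and colour of its vertex. Let $d\xi$ be the Lebesgue–Poisson measure on finite sets of vertices, with intensity $dx$ for colour $0$ and $\frac12dx$ for each other colour.

Each field factor in (1.3) provides one further end. Those from the $P_i$ are called *probes*, and those from the $F_i$ are called *sources*. The position of a source is always integrated over its cell, with a factor $m^{-1/2}$. This multiplies each $F_i$ by a positive constant, which only affects the choice of the $\varepsilon_k$.

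Ends are covered by two kinds of *objects*.

- A *dot* covers an end of colour $0$ at $x$. It consists of a replica index and a loop with measure $\sum_{n\le m}n^{-1}e^{\alpha n}W^{n/m}_{x,x}$, where $W^T_{x,y}$ is the unnormalized bridge measure.
- A *line* covers two ends of nonzero colours $a,a'$ at $x,y$. Its path has measure $\sum_n(J_n+kA_n)e^{\alpha n}W^{n/m}_{x,y}$, where $k$ is the number of its ends that are sources or probes. It has a label $(r,\tau)\in\{\pm1\}^2$, which gives its replica and its direction. It carries the factor $s_a(r,\tau)s_{a'}(r,-\tau)$, where $s(r,\tau)=\frac12(1,r,i\tau,-ir\tau)$.

**LEMMA 2.1.** *The expectation of a normally ordered monomial, multiplied by $Z^2$, is the integral of $e^{-g\mathcal U}$ over $d\xi$ and over all coverings of the ends by objects.*

PROOF. In Ginibre's representation [13], a rooted loop with $n$ legs has weight $e^{\alpha n}/n$. An open path with $n\ge1$ legs, joining a factor $\psi^*$ to a factor $\psi$, has weight $e^{\alpha n}$. Now

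$$\phi^a=\sum_r\big[s_a(r,+)\psi_r^*+s_a(r,-)\psi_r\big],\qquad \sum_{a=1}^4s_a(r,\tau)s_a(r',\tau')=\mathbb 1\{r=r',\tau=-\tau'\}.$$

Summing over the colours of the nodes therefore concatenates the lines into directed paths of definite replica. A cycle through $k$ nodes gets the weight $1/k$ for each replica. By (2.4), the cycles and dots reproduce the loop weights, and the open chains reproduce the weights of the open paths. All sums converge absolutely by (2.2). □

For every fixed $s$, the path measure of an object with given ends satisfies

$$\int e^{s(T(\omega)+|Y(\omega)|)}\le C, \tag{2.5}$$

with $C_m$ in place of $C$ for dots and for lines ending in a probe. Indeed, $\log E(e^{s/m})\le1+\log m+e^s$, so $J(e^{s/m})\le C$ and $A(e^{s/m})\le C\sqrt m$. Counting successive exits from unit balls gives $\mathbb E\,e^{s|Y|}\le Ce^{CT}$ for Brownian motion. This settles lines ending in a source. For a bridge, apply this bound to one half and bound the heat kernel of the other half by $C(1+T^{-d/2})$.

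### 2.3. *Clusters.*

For a finite set $\mathcal C$ of objects, let $\Phi(\mathcal C)$ be the Ursell function of $e^{-g\mathcal U}$. This is the Mayer sum over connected graphs, multiplied by the Boltzmann factors of the single objects. For a family $\eta$ of ends without probes, let $U(\eta)$ be the integral of $\Phi$ over all coverings of $\eta$.

The *degree* of $\eta$ is the number of objects needed to cover it. We call $\eta$ *even* if each of the colours $1,\dots,4$ occurs an even number of times, and *odd* if each occurs an odd number of times. In either case $\eta$ is *neutral*. The energy is invariant under changing all $r$ and under reversing all paths. These operations change the signs of $s_2,s_4$ and of $s_3,s_4$, respectively. The number of ends of nonzero colour is even. Hence

$$U(\eta)=0\quad\text{unless $\eta$ is neutral.} \tag{2.6}$$

In particular, $U$ is real.

A *class* is a pair (cell, colour). Let $\mathbf k$ list the numbers of ends of $\eta$ in each class, and let $\mathbf k!$ be the product of their factorials. Let $Y(\mathbf k)$ be a smallest connected set of cells that contains these ends. For a kernel $U$, let $\bar U(\mathbf k)$ be the supremum of $|U(\eta)|$ over all $\eta$ with numbers $\mathbf k$. Put

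$$\|U\|_n=\sup_c\sum_{\mathbf k:\ \deg\mathbf k=n,\ Y(\mathbf k)\ni c}\frac{\bar U(\mathbf k)}{\mathbf k!}e^{2M|Y(\mathbf k)|}.$$

**LEMMA 2.2.** *For every fixed $s$, every $n\ge1$ and every cell $c$,*

$$\sum_{\deg\mathbf k=n}\frac1{\mathbf k!}\sup_\eta\int|\Phi(\mathcal C)|\,e^{s(T(\mathcal C)+|Y(\mathcal C)|)}\,\mathbb 1\{c\in Y(\mathcal C)\}\le C_m^ng^{n-1}.$$

*The integral runs over the coverings of $\eta$, with absolute weights. In particular, $\|U\|_n\le C_m^ng^{n-1}$, also with any larger fixed exponent in place of $2M$.*

PROOF. The sum is at most $1/n!$ times a sum over $n$ labelled objects and the classes of their ends. Apply (1.4) with $f_{ij}\le gu(\omega_i,\omega_j)$. Root the tree at an object whose trace contains $c$, and integrate from the leaves. By (2.1) and (2.5), each child of $\omega$ contributes a factor $C_mgT(\omega)$. An object with $j$ children then contributes $C_mj!$, because $T^j\le j!e^T$. By Cayley's formula, the product of these factorials sums to at most $C^nn!$ over all trees. □

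The next lemma is the reason for taking long lines.

**LEMMA 2.3.** *There is a decomposition $U=U_{\rm piece}+U_{\rm short}+U_{\rm rem}$ with the following properties.*

(i) *$U_{\rm piece}\ge0$ lives on families of degree one and on odd families of degree two. It is at least $1/C$ on an end of colour $0$. On two ends of equal colour it is at least $1/C$ if they lie in equal or adjacent cells and are not both sources, and at least $1/C_m$ if $|Y|\le D$. On four node ends of different colours in one cell it is at least $g/C$.*

(ii) *$U_{\rm short}$ lives on even families of degree two with $|Y|\le D$, and $|U_{\rm short}|\le C_mg$.*

(iii) *For any constant $C_*$ fixed before $m$,*

$$\sum_{n\ge2}C_*^nK^{n-2}\|U_{\rm rem}\|_n\le Cm^{-1/8}g. \tag{2.7}$$

PROOF. In degree one put $U_{\rm piece}=U$. For two equal colours the label factors sum to one, so $U$ is the integral of the Boltzmann factor of a single path. This factor tends to one as $g\to0$. By (2.5), a fixed fraction of the mass of $J$ lies on durations in $[1,C]$. Further, $A(1)\ge\sqrt m-1$, while durations below $T_0$ carry mass at most $eE(e^{-1/(T_0m)})^{1/2}\le e\sqrt{1+T_0m}$. So $m^{-1/2}A$ gives mass at least $1/C$ to durations in $[1/C,C]$. The lower bounds in degree one follow.

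Now take four ends of colours $1,2,3,4$. Up to an error of norm $C_mg^2$, we may replace $\Phi$ by $-gu\,\mathbb 1\{r=r'\}$. Write the energy of two lines with directions $\tau,\tau'$ as $u_{\rm s}+\tau\tau'u_{\rm a}$, where $u_{\rm s}\ge0$. For $r=r'$, the product of the label factors is $-1/16$ for the pairing $(12)(34)$ and $\tau\tau'/16$ for the other two. The first-order term is therefore

$$\frac g2\int_{(12)(34)}u_{\rm s}-\frac g2\int_{(13)(24)}u_{\rm a}-\frac g2\int_{(14)(23)}u_{\rm a}. \tag{2.8}$$

We define $U_{\rm piece}$ as the first summand.

Condition on the duration $T=n/m$ of a line and on its displacement $y$ in the covering space. Let $q_s$ be the density of the bridge at time $s$, and put $k_s=m^{-1}\sum_{j<n}q_{(j+s)/m}$. The expected energy of two lines is $\int_0^1\langle k_s,v_m*k'_s\rangle\,ds$. Reversing the second line replaces $k'_s$ by $k'_{1-s}$. If $1\le T\le C$ and $|y|\le C$, then $k_s\ge1/C$ near the ends. This gives the last bound in (i).

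With $\sigma=s\wedge(T-s)$, we have

$$\|q_s\|_2\le C(1+\sigma^{-d/4}),\qquad \|\partial_sq_s\|_2\le C(1+\sigma^{-d/4})\,\sigma^{-1}(1+|y|/\sqrt T).$$

Let $k_s^\circ$ be $k_s$ without its first and last terms. Since $d\le3$,

$$\|k_s-k_s^\circ\|_1\le\frac2m,\qquad\|k^\circ_s\|_2\le C(1+T),\qquad\|k_s^\circ-k^\circ_{1-s}\|_2\le Cm^{-1/4}(1+T)\Big(1+\frac{|y|}{\sqrt T}\Big).$$

Also $\|v_m\|_1\le C$, $\|v_m\|_2\le Cm^{3/4}$ and $\|v_m\|_\infty\le Cm^{3/2}$. Young's inequality and integration over durations and displacements give $|\int u_{\rm a}|\le Cm^{-1/4}$.

On the other hand, (2.1) and (2.5) give $|\int u_{\rm a}|\le Cm^{3/2}e^{-s|Y|}$ for any fixed $s$. Take the geometric mean of the two bounds with exponents $13/14$ and $1/14$. The last two terms of (2.8) then have norm at most $Cm^{-1/8}g$.

Let $U_{\rm short}=U$ on the families named in (ii). By Lemma 2.2, the other even families of degree two have norm at most $m^{-1/8}g$ if $D$ is large. The degrees $n\ge3$ contribute at most $C_mg^2K=C_m\ell^{-1/4}g$ to (2.7). □

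A family of ends with weight $U_{\rm piece}$ is called a *piece*. According to its number of ends, it is a *cap*, an *edge* or a *cross*.

### 2.4. *Wirings.*

Let $\eta$ be neutral, and let $Y$ be a connected set of cells containing it. We construct a random covering of $\eta$ by pieces, called a *wiring*. It may use new nodes, each uniformly distributed in a prescribed cell.

1. Join each source by an edge to a new node in its cell. The second end of that node takes the place of the source.
2. Put a cap on each end of colour $0$. In every other class, choose a maximal matching uniformly and join the matched ends by edges. At most one end per class is left over.
3. If $\eta$ is odd, place a cross on four new nodes in a fixed cell of $Y$. Their second ends also count as left over.
4. Each colour now has an even number of leftover ends. By a fixed rule, pair them along edge-disjoint paths in a spanning tree of $Y$. Realize each path by a chain of edges with one new node in each interior cell.

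A wiring has at most $8+4d\le20$ new nodes per cell. Consider the measure given by the weights of the pieces and by $d\xi$ for the new nodes. Let $\zeta$ be the density of the law of the wiring with respect to this measure.

**LEMMA 2.4.** *Let $\Omega$ be a configuration of pieces with at most $K$ vertices per cell and at most four sources. Fix $Y$ and a neutral $\mathbf k$ of degree $n$. Put $\iota=1$ in the odd case and $\iota=0$ in the even case. Summing over all corresponding wirings $\gamma$ contained in $\Omega$, we have*

$$\sum_\gamma\zeta(\gamma)2^{|\gamma|}\le\frac{C^{n+|Y|}K^n}{\mathbf k!}(gK)^{-\iota},$$

*where $|\gamma|$ counts pieces. If $\gamma$ must contain a given piece, then $K^n$ may be replaced by $K^{n-1}$. The constant does not depend on $t$ or $M$.*

PROOF. A maximal matching with $j$ edges on $k$ ends has probability $2^jj!/k!$. By Lemma 2.3(i), $\zeta2^{|\gamma|}$ is at most $C^{n+|Y|}g^{-\iota}$ times the product of these probabilities. In $\Omega$ there are at most $(CK)^j/j!$ choices for the $j$ edges of a class, and at most $K^k/k!$ choices for $k$ caps.

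A chain is determined by its first directed edge. The cross determines the four chains attached to it. The extensions to sources cost a bounded factor. Altogether there are $n-\iota$ choices of order $K$. Prescribing a piece, together with its role in the wiring, removes one of them. □

## 3. Positivity: Proof of Theorem 1.5.

Let $\mathcal Z$ be $Z^2$ times the left-hand side of (1.3). By Lemma 1.6, the theorem reduces to the following statement.

**PROPOSITION 3.1** (Positive representation). *There are a positive measure $\pi$ and, for each $\Omega$ in its domain, a polymer system satisfying the hypothesis of Lemma* 1.6, *such that $\mathcal Z=\int\Xi_\Omega\,\pi(d\Omega)$.*

The idea is to represent every signed cluster as a small marked part of a configuration of pieces. This works where the density is below $K$. Denser regions are emptied, and superstability pays for the operation. Since edges are unoriented, the ends left behind can be rejoined locally, up to parity. An auxiliary field carries the remaining parities without creating new nodes.

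### 3.1. *Adding zero twice.*

Expand the product in (1.3), and call $i$ *active* if $P_i$ is chosen. Apply Lemma 2.1, and call the vertices in $\xi$ *primary*. We now allow ends other than probes to be covered in two further ways.

A *counterterm* covers a family $\eta$ whose cells each contain at most $K$ primary vertices. It is either *bare*, with weight $-U_{\rm rem}(\eta)$, or *wired*, with weight $U_{\rm rem}(\eta)$ and a random wiring in $Y(\mathbf k)$.

A *ghost* assigns a flux $\mathsf f\in\mathbb Z_2^4$ to each bond between adjacent cells and a bit $\mathsf b\in\{0,1\}$ to each cell. Its boundary is

$$\partial(c)=\mathsf b(c)(1,1,1,1)+\sum_{\text{bonds at }c}\mathsf f .$$

It covers exactly one end in each class $(c,a)$ with $\partial_a(c)=1$, and no other end. Its weight is

$$t^{\#\{\mathsf f\ne0\}}\;g^{\#\{\mathsf b=1\}}\;K^{-\#\{\text{covered ends}\}/2}.$$

The cells with a bit or with an incident nonzero flux form components, connected through the nonzero fluxes. The ends of each component are neutral. A component is either *bare*, with sign $+$, or *wired* within its own set of cells, with sign $-$.

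The law of a wiring has mass one, so the bare and wired versions cancel. Only configurations with no counterterm and zero ghost contribute, and the total weight is still $\mathcal Z$. Absolute convergence persists, because counterterms and ghosts cover a bounded number of ends in a given volume.

Choose $M_0$ so that there are at most $e^{(M_0-2)n}$ connected sets of $n$ lattice sites through a given site. Put $M_1=M_0+2$. A ghost component with cell set $Y$ has degree at most $2|Y|$ and at least $|Y|-1$ nonzero fluxes. It has a bit if it is odd or consists of one cell. By Lemma 2.4 we can therefore fix $t$ so that, for large $K$, every $\Omega$ as in that lemma and every cell $c$,

$$\sum_{\text{components with }Y\ni c}\ \sum_{\gamma\subset\Omega}(\text{weight})\,\zeta(\gamma)\,2^{|\gamma|}e^{M_1|Y|}\le\frac14. \tag{3.1}$$

We then fix $M\ge21$ so that $e^M$ exceeds both $2e^{M_1}/t$ and the constant of Lemma 2.4.

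### 3.2. *Defects.*

Let $n_c$ be the number of vertices in $c$, including the new nodes of all wirings. Put $\mathcal E_c=\min(n_c^2,n_c/g)$. For a block $B$, let $\mathcal E(B)=\sum_{c\subset B}\mathcal E_c$, increased by $K^2$ if $B$ meets the support of an active pair. Extend $\mathcal E$ additively to unions of blocks. Call $B$ *bad* if $\mathcal E(B)\ge K^2$. Outside the bad blocks we have $n_c\le K$.

**Choice of a boundary layer.** Group the bad blocks into *islands*, joining two of them when their $R$-neighbourhoods in the block lattice overlap. For one island, let $D_j$ be its $j$-neighbourhood. Then $\mathcal E(D_R)\le(2R+1)^d\mathcal E(D_0)$. If $R$ is large in terms of $\vartheta$, there is a smallest $j\in\{1,\dots,R-2\}$ with $\mathcal E(D_{j+2})\le(1+\vartheta)\mathcal E(D_{j-1})$, since otherwise $\mathcal E(D_j)$ would grow exponentially.

Let $X_1\subset X_2\subset X_3\subset X_4\subset X$ be the unions of $D_{j-1},D_j,D_{j+1},D_{j+2},D_R$ over the islands. For each island, and hence for any collection of islands,

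$$\mathcal E(X_4\setminus X_1)\le\vartheta\,\mathcal E(X_1). \tag{3.2}$$

**Red and free parts.** Concatenate the lines through the nodes in $X_3$ into maximal *strands*. An object is *red* if it is a dot in $X_2$, or if it belongs to a strand in which some line has an end in $X_2$.

A primary vertex is *removed* if it has no end covered by the ghost and either lies in $X_2$, or lies in $X_3$ and carries a red line. A counterterm is *red* if it has an end at a removed vertex, or an end or a new node in $X_2$. All ends of removed vertices are covered by red objects or red counterterms.

Apply the Mayer expansion to the objects that are not red:

$$e^{-g\mathcal U}=e^{-g\mathcal U(\mathrm{red})}\sum_{\text{partitions}}\ \prod_{\mathcal C}\Phi(\mathcal C)\Big[1+\big(e^{-g\mathcal U(\mathcal C,\mathrm{red})}-1\big)\Big].$$

Clusters that take the first term are *free*, and the others are *attached*.

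Free clusters and bare counterterms that are not red may occupy exactly the same families of ends. These are the families that avoid $X_2$ and the removed vertices. Exchanging one for the other changes neither the counts $n_c$ nor the red part. Therefore the term $U_{\rm rem}$ cancels between them. The free part now consists of pieces, short clusters and wired counterterms.

**Grouping.** Consider the following connected sets of cells:

- the $R$-neighbourhoods of the bad blocks;
- the traces of the red objects and of the attached clusters;
- the sets $Y(\mathbf k)$ of the red counterterms;
- for each active pair, a smallest connected set containing its support.

Add the cell sets of those wired ghost components that meet one of them. Link two sets if they meet a common block. A *defect* $\Gamma$ is a maximal linked class, together with everything listed in it. Let $Y(\Gamma)$ be the union of its sets, and $Y_0(\Gamma)$ the union without the ghost components. Let $\mathcal B(\Gamma)$ be the connected set of blocks that meet $Y(\Gamma)$.

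The *loose ends* of $\Gamma$ are the ends of its red objects, attached clusters and red counterterms, except for probes and ends at removed vertices. For each active $i$ in $\Gamma$, we add the sources of $F_i$ to the loose ends.

Objects in different connected components of $Y_0(\Gamma)$ do not interact. So the symmetries that gave (2.6) act on each component separately. Counterterms are neutral, a removed node has two ends of equal colour, and $P_i$ has the charge of $F_i$. Hence the sum over labels vanishes unless the loose ends in each component are neutral. We keep only such defects.

**Repair.** Delete the red objects, attached clusters, red counterterms with their wirings, probes and removed vertices of $\Gamma$.

By neutrality, there is a ghost on a spanning forest of $Y_0(\Gamma)$, with at most one bit per component, whose boundary is the parity of the loose ends. Choose one by a fixed rule, and add it modulo two to the bare part of the ghost. In a class with an odd number of loose ends, the bare ghost then either releases its end or takes over a uniformly chosen loose end.

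Finally, put caps on the loose ends of colour $0$. In every other class, join the uncovered ends by the edges of a uniform perfect matching. No vertex is created.

### 3.3. *The polymer system.*

A *base configuration* $\Omega$ consists of vertices, the sources of all $F_i$, a bare ghost, and pieces that cover the remaining ends. We require $\sum_{c\subset B}\mathcal E_c<K^2$ for every block. Let $\pi$ be the product of $d\xi$ with the weights of the ghost and of the pieces. This is a positive measure.

Repair every defect. Replace each short cluster by two pieces, using a uniformly chosen matching of equal colours. These operations are probability kernels, so they preserve the total weight. Regard all remaining wirings as ordinary pieces and nodes. The result is a base configuration: no count has increased, and a cell of $X_2$ retains at most $24$ vertices.

The original configuration is recorded by four kinds of polymers. They are subsets of the finite set made up of the pieces of $\Omega$, the cells and the blocks.

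1. A short cluster occupies its two pieces.
2. A wired counterterm of the free part occupies its pieces. Its activity is $U_{\rm rem}\zeta$.
3. A wired ghost component outside the defects occupies its pieces and its cells. Its activity is minus its weight times $\zeta$ if it avoids the cells of the ghost of $\Omega$, and zero otherwise.
4. A defect occupies the pieces of its repair and of its wired ghost components, the cells $Y(\Gamma)$ and the blocks $\mathcal B(\Gamma)$.

In cases 1 and 4, the activity is the original weight times the probability of the replacement, divided by the weight of the replacement. It is integrated over everything that was deleted. Polymers occupying the same subset have their activities added.

We check that disjointness is the only constraint between polymers.

- The counts in $\mathcal B(\Gamma)$ are determined by $\Omega$ and $\Gamma$. So are the bad blocks there and the sets $X_1,\dots,X_4$. Blocks outside all defects have the counts of $\Omega$ and are not bad.
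- The free part avoids $X_2$ exactly when every piece of $\Omega$ with an end in $X_2$ belongs to the defect concerned. This is a condition on $\Omega$ and $\Gamma$.
- The bound $K$ on primary vertices at the ends of a counterterm can fail only in bad blocks. There $\Omega$ and $\Gamma$ determine which vertices are primary.
- A kept node in $X_3$ that carries a red line must have had its other end covered by the ghost. This too is a condition on $\Omega$ and $\Gamma$. Other kept nodes outside $X_2$ impose nothing on the free part.
- The ghost weight is a product over bonds and cells, and $\Gamma$ changes the ghost only inside $Y_0(\Gamma)$. Different defects do not interact.

We include these conditions in $z(\Gamma)$ as indicators. Then $\mathcal Z=\int\Xi_\Omega\,\pi(d\Omega)$.

It remains to show that each kind of polymer contributes at most $1/4$ to the sum in Lemma 1.6. For the first kind, a piece has at most $C_mK$ possible partners, so the contribution is at most $C_mgK=C_m\ell^{-1/4}$. For the second kind, Lemma 2.4 and (2.7) give the bound

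$$(gK)^{-1}\sum_nC^nK^{n-1}\|U_{\rm rem}\|_n\le Cm^{-1/8}.$$

The third kind is covered by (3.1).

### 3.4. *The weight of the defects.*

**LEMMA 3.2.** *Fix $\Omega$, a nonempty set $\mathcal D$ of blocks and a set $\mathcal I$ of indices. Summing over the defects with bad blocks $\mathcal D$ and active indices $\mathcal I$, we have*

$$\sum_\Gamma|z(\Gamma)|\,2^{\#\text{pieces}}e^{M_1|Y(\Gamma)|}\le e^{-\sqrt K|\mathcal D|}\prod_{i\in\mathcal I}C(k_i)\|P_i\|.$$

*Here $k_i$ bounds the degree and the diameter of the $i$th pair. The constant $C(k)$ may depend on all parameters up to $g$, but not on the volume.*

PROOF. The sets $X_1,\dots,X_4,X$ now refer to $\mathcal D$, so $X$ has at most $C_R\ell^d|\mathcal D|$ cells. Call a factor *negligible* if it is at most $\exp(C_\ell\sqrt K|\mathcal D|)\prod_iC(k_i)$. We fix the probes; their integration gives $\prod_i\|P_i\|$.

We also fix the following numbers, to be summed at the end:

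- the counts $n_c$ for $c\subset X$, which determine $X_1,\dots,X_4$;
- the number $p_c$ of removed nodes in $c$;
- the number $h_c\le2p_c$ of counterterm ends at these nodes.

If $h_c>0$, then $p_c\le K$. Put $\varrho_c=\min(n_c,K)+\sqrt K$ for $c\subset X$, and $\varrho_c=2K$ otherwise. In $X$ we have $\varrho_c^2\le2\mathcal E_c+2K$.

*Step* 1: *Ghosts and repairs.* By (3.1), the wired ghost components of $\Gamma$ sum to at most $2^{|Y_0|}$. Each component of $Y_0$ contains a bad block. So the change of fluxes and bits costs at most $t^{-|Y_0|}g^{-|\mathcal D|}$. Together with $e^{M_1|Y_0|}$, this gives $e^{M|Y_0|}$ up to a negligible factor. We distribute $e^{M|Y_0\setminus X|}$ over the red objects, attached clusters, red counterterms and active pairs.

Consider a class in $c$ with $k$ loose ends of nonzero colour. The inverse weights of the edges of $\Omega$ inside $c$ sum to at most $C\varrho_c$. If $k=2j$, the sum over repairs contained in $\Omega$ is therefore at most

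$$\frac{2^jj!}{k!}\cdot\frac{(C\varrho_c)^j}{j!}\le\frac{(C\varrho_c)^{k/2}}{k!}.$$

If $k$ is odd, the same computation gives $K^{1/2}(C\varrho_c)^{(k-1)/2}/k!$ when the ghost takes an end. It gives $K^{-1/2}(C\varrho_c)^{(k+1)/2}/k!$ when the ghost releases one. Both agree with the even case, up to a factor $\sqrt K$ that is needed only in $X$ and is negligible. For colour $0$ we get $(C\varrho_c)^k/k!$.

Thus the sum over repairs is bounded by a generating function. Each loose end is summed over all classes with activity $(C\varrho_c)^{1/2}$, or $C\varrho_c$ for colour $0$. Each kernel is replaced by its supremum over the positions of the loose ends in their cells.

*Step* 2: *Attached clusters.* We use $|e^{-x}-1|\le x$, (2.1) and Lemma 2.2. The ends of an attached cluster lie outside $X_2$. In degree $n$, the product of their activities is at most $C^nK^{n-1}$ times the largest $\varrho_{c'}$ among them. Since $C_mgK$ is small, the attached clusters sum to at most

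$$\exp\Big(g\sum_cw_cT_c(\mathrm{red})\Big),\qquad w_c=C_m\sum_{c'\not\subset X_2}e^{-|c-c'|}\varrho_{c'}.$$

Note that $gw_c\le C_m\ell^{-1/4}$ and $w_{c'}\le e^{|c-c'|}w_c$.

*Step* 3: *Superstability.* Let $q_c$ count the removed vertices of colour $0$ and the new nodes of red counterterms in $c$. For $c\subset X_2$ we have $n_c\le p_c+q_c+24$. Give each of these $q_c$ vertices an extra factor $e$. In exchange we gain $e^{-(n_c-p_c-24)_+}$ for each $c\subset X_2$. After dropping their repulsion, the red dots sum to a negligible factor.

Put $\theta_c=c_2\min(gp_c,1)$ for $c\subset X_2$, and $\theta_c=0$ otherwise. The constant $c_2\le1$ is chosen in Step 6. Apply (2.2) to the red lines, and use $c_0gT_c^2\ge\theta_cT_c-\theta_c^2/(4c_0g)$. At the price of the factor $\exp\sum_c\theta_c^2/(4c_0g)$, the lines no longer interact. Each carries the weight

$$\exp\Big(\sum_c\big(gw_c+C_mg+\ell^{-2}-\theta_c\big)T_c(\omega)+M|Y(\omega)\setminus X|\Big),$$

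where $\ell^{-2}$ accounts for the chemical potential.

Let $\tilde J(x,y)$ be the resulting symmetric kernel of a line between two nodes. Put $\kappa=\ell^{-15/8}$ and $\delta=\ell^{-31/32}$. We claim that, for $x\in c\subset X_3$,

$$\int\tilde J(x,y)\cosh(\delta|x-y|)\,dy\le1-c_1\theta_c+Cgw_c+\kappa, \tag{3.3}$$

with $0<c_1\le1/2$. The left-hand side is an expectation for Brownian motion from $x$, with a random duration $T\ge1$ of law $J$. Since $\mathbb E[T_c\wedge1]\ge1/C$, we have $\mathbb Ee^{-\theta_cT_c}\le1-c_1\theta_c$. The positive terms in the exponent sum to at most $T+M|Y|$. They also sum to at most

$$gw_cTe^{|Y|}+(C_mg+\ell^{-2})T+M|Y|\,\mathbb 1\{|Y|\ge\ell\}.$$

By (2.5), these terms and the hyperbolic cosine add at most $C(gw_c+C_mg+\ell^{-2}+e^{-\ell}+\delta^2)$. This proves (3.3).

*Step* 4: *Red strands.* Put

$$\kappa_c=\kappa+\frac{h_c}{p_c+1},\qquad b_c=1-c_1\theta_c+Cgw_c+\kappa+\kappa_c\in[\tfrac12,4].$$

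Give each removed node the weight $1/b_c$. This costs

$$\prod_cb_c^{p_c}\le\exp\sum_c\big[p_c(-c_1\theta_c+Cgw_c+2\kappa)+h_c\big]. \tag{3.4}$$

By (3.3) and Schur's test, $b-\tilde J$ dominates multiplication by $\kappa_c$ on $L^2(X_3)$. So $\mathcal G=(b-\tilde J)^{-1}$ is the convergent sum over chains of removed nodes, and $\|\mathcal G\|\le1/\kappa$. Let $W=\exp(\delta\operatorname{dist}(\cdot,X_3^{\rm c}))$. The symmetric part of $W\tilde JW^{-1}$ is controlled by (3.3) as well. As in the Combes–Thomas argument [9], this gives

$$\|W\mathcal GW^{-1}\|\le1/\kappa. \tag{3.5}$$

We sum over the colours of the interior nodes of a strand before taking absolute values. A strand then has four labels. For an open strand, the factor $4$ is cancelled by the two terminal factors $|s_a|=1/2$. The closed strands sum to at most $\det(1-b^{-1}\tilde J)^{-2}\le e^{C|X|/\kappa}$, which is negligible.

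The open strands pair up terminals, where a removed node between two counterterm ends counts as a strand without lines. Their generating function is the exponential of the total weight of one strand. Apart from single lines with no removed node, this weight is bounded by the admissible part of $\frac12\langle f,\mathcal Gf\rangle$. Here $f=f_1+f_2+f_3$ collects three types of terminals.

- *Counterterm ends at removed nodes.* Give them the activity $x_c=h_c/\sqrt{p_c+1}$, so that $f_1=\sum_cx_c\mathbb 1_c\le2\sqrt K$. Extracting the term with $h_c$ terminals costs $h_c!\,x_c^{-h_c}\le(p_c+1)^{h_c/2}$.
- *Loose ends outside $X_3$.* With the activities of Step 1, they give $f_2\le C_m\sqrt K\,e^{-\operatorname{dist}(\cdot,X_3^{\rm c})}$.
- *Probes and loose ends inside $X_3$.* There are at most eight of the latter per cell, since they are sources or share a node with the ghost. Give each such terminal the reciprocal of their number in its cell as activity. This costs a negligible factor, and $f_3\le C_m$.

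Strands with a terminal of the third type, which include the single lines just mentioned, have total weight at most $C_\ell\sqrt K|\mathcal D|$. Next,

$$\langle f_1,\mathcal Gf_1\rangle\le\sum_cx_c^2/\kappa_c\le\sum_ch_c.$$

Every other strand starts outside $X_3$. Being red, it visits a removed node in $X_2$, at distance at least $\ell$ from $X_3^{\rm c}$. By (3.5), these strands have total weight at most

$$\langle\mathcal Gf_2,\,b\,\mathbb 1_{X_2}\mathcal Gf\rangle\le C_m\kappa^{-2}e^{-\delta\ell}K|X|\le\ell^{-1}K|\mathcal D|.$$

*Step* 5: *Red counterterms.* We assign the factors depending on $h_c$ in Step 4 to the counterterm ends at removed nodes. Each such end then carries at most $(C\varrho_c)^{1/2}$, just like a loose end, with $C$ independent of $m$. A counterterm also carries at most $e^{(M+20)|Y|}$ from Steps 1 and 3, and its set $Y$ meets $X_3$.

In degree $n$, the product of the activities is at most $C^nK^{n-2}\max_{c\in Y}\varrho_c^2$. If $Y\not\subset X_4$, then $|Y|\ge\ell$. By (2.7), the red counterterms sum to at most

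$$\exp\Big(Cm^{-1/8}g\Big[\sum_{c\subset X_4}\varrho_c^2+e^{-\ell}K^2|X|\Big]\Big).$$

By (3.2) and $K^2|\mathcal D|\le\mathcal E(X_2)$, this is at most $\exp(Cm^{-1/8}g\,\mathcal E(X_2))$ times a negligible factor.

*Step* 6: *Collecting the terms.* Choose $c_2\le2c_0c_1$. For $c\subset X_2$,

$$\frac{\theta_c^2}{4c_0g}-c_1\theta_cp_c-(n_c-p_c-24)_+\le-c_3\,g\,\mathcal E_c+C.$$

The extra terms $K^2$ in $\mathcal E(X_2)$ that come from active pairs are absorbed in the constants $C(k_i)$.

Two terms of (3.4) remain. For $c\subset X_3$, the cells at distance at least $\ell$ contribute at most $\kappa/g$ to $w_c$. For $c\subset X_1$ there are no other contributions. In $X_4\setminus X_1$ we have $p_c\le n_c\le K$. Hence (3.2) gives

$$g\sum_cp_cw_c\le C_m\vartheta\,g\,\mathcal E(X_2)+\kappa\sum_cp_c+C_\ell|\mathcal D|.$$

Further, $n_c\le\sqrt{\mathcal E_c}+g\mathcal E_c$ and $\sum_{c\subset B}\sqrt{\mathcal E_c}\le\ell^{3/2}(K+\mathcal E(B)/K)$. By (2.3),

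$$\kappa\sum_cp_c\le C_R\,\kappa\,\ell^{3/2}\,\mathcal E(X_2)/K=C_R\,\ell^{-1/8}g\,\mathcal E(X_2).$$

Also $\ell^{-1}K|\mathcal D|\le\ell^{-3/4}g\,\mathcal E(X_2)$. Up to a negligible factor, the total is therefore at most

$$\exp\Big(-\big[c_3-Cm^{-1/8}-C_m\vartheta-C_R\ell^{-1/8}\big]\,g\,\mathcal E(X_2)\Big).$$

Choose $m$, then $\vartheta$ and $R$, and then $\ell$, so that the bracket is at least $c_3/2$. Half of this gain makes the sum over $n_c,p_c,h_c$ converge, at the negligible cost $g^{-C|X|}$. The other half is at most $\exp(-\frac14c_3\ell^{-1/4}K|\mathcal D|)$. For small $g$, that is, for large $K$, this beats $\exp((C_\ell+1)\sqrt K|\mathcal D|)$. □

### 3.5. *End of the proof of Proposition* 3.1.

Let $\varepsilon_k\le e^{-\sqrt K}/C(k)$. Since $|\mathcal B(\Gamma)|\le|Y(\Gamma)|$, we have

$$2^{|\Gamma|}\le2^{\#\text{pieces}}e^{M_1|Y(\Gamma)|}e^{-M_0|\mathcal B(\Gamma)|}.$$

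The supports of the pairs are disjoint, so at most $\ell^d$ of them meet a given block. By Lemma 3.2, the defects containing a block $B$ contribute at most

$$\sum_{\mathcal B\ni B\text{ connected}}e^{-M_0|\mathcal B|}\Big[\big(1+e^{-\sqrt K}\big)^{(1+\ell^d)|\mathcal B|}-1\Big].$$

This is less than $1/4$ for large $K$. A defect that contains a given piece or cell also contains a block determined by it. This proves Proposition 3.1 and Theorem 1.5. □

## 4. Differentiability of the pressure: Proof of Theorem 1.1.

We keep the units of Section 2.1, so that the torus does not depend on $\beta$. The parameters are $\alpha=\beta\mu$ and $\beta$. The latter enters only through the pair potential $w_\beta(x)=\lambda\beta v(\sqrt{m\beta}\,x)$. Let $O$ be either the number of particles in a cell $c$, or $\frac12\sum_{i\ne j}\mathbb 1_c(x_i)w(x_i-x_j)$ for a bounded $w$ of range less than one.

**PROPOSITION 4.1** (Nearby states agree). *Let $|\Lambda_n|\to\infty$. Let two sequences $(\alpha_n^\pm,\beta_n^\pm)$ converge to the same point $(\alpha,\beta)$ of the window. Then the expectations of $O$ in the two Gibbs states differ by $o(1)$.*

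The idea is that the stability of (1.3) carries the inequality over to two replicas in slightly different states. After a suitable rotation of their phases, the inequality says that a square is nonpositive.

PROOF. *Step* 1: *A measurement.* Divide the torus into cubes of $5^d$ cells, indexed by $x\in\mathbb Z^d$, ignoring a remainder of surface order. In each cube, place a translate $O_x$ of $O$ at the centre, and let $c_x$ be a corner cell.

In each replica, measure the modes $\mathbb 1_{c_x}$ with the coherent-state resolution of the identity, and measure the particle positions outside the cells $c_x$. This gives random variables $z^r_x\in\mathbb C$ and $\Delta_x=O_x^+-O_x^-$. The expectation of a polynomial in the variables at $x$ is the quantum expectation of a normally ordered polynomial supported in that cube. This correspondence respects the charge, and it is multiplicative over different cubes.

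Let $\mathbb P_n$ be the law of the outcomes when both replicas have the parameters $(\alpha,\beta)$. Let $\mathbb Q_n$ be the law when they have the parameters $(\alpha_n^\pm,\beta_n^\pm)$.

Apply Theorem 1.5 to $1-\varepsilon(P^++P^-)$, where $P^r$ is a power of $|z_x^r|^2$ or of a local particle number. This shows that all local moments are bounded, uniformly in the parameters and in the volume.

For two states proportional to $e^{-H}$ and $e^{-H'}$, the two relative entropies add up to the difference of the two expectations of $H'-H$. The moment bounds and monotonicity under measurement therefore give

$$\operatorname{Ent}(\mathbb Q_n\mid\mathbb P_n)=o(|\Lambda_n|). \tag{4.1}$$

Along a subsequence, $\mathbb Q_n$ converges locally, with all moments, to a stationary law $\mathbb Q$. Suppose for a contradiction that $\mathbb E_{\mathbb Q}\Delta_0\ne0$.

*Step* 2: *An exponential bound.* For a small $s\ne0$, put

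$$\mathsf A_x=(\operatorname{Re}z_x^+)^2-(\operatorname{Re}z_x^-)^2+s\Delta_x,\qquad \mathsf B_x=(\operatorname{Im}z_x^-)^2-(\operatorname{Im}z_x^+)^2-s\Delta_x .$$

These correspond to $\phi^1_{c_x}\phi^2_{c_x}+s\Delta_x$ and $\phi^3_{c_x}\phi^4_{c_x}-s\Delta_x$, since the ordering constants cancel between the replicas. All their terms are odd under the exchange of the replicas and even under the other two symmetries. So both define admissible pairs when $|s|$ is small.

Fix $n_1\in\mathbb N$ and $u\in\{1,\dots,n_1\}^d$. Let $\chi_{x,u}=\mathsf A_x\mathsf B_{x+u}$, which is neutral. Let $\mathcal M$ be a set of sites for which the pairs $\{x,x+u\}$ are disjoint. For $x\in\mathcal M$, let $\Pi$ be the product of $1-h\chi_{y,u}+h^2\chi_{y,u}^2$ over any subset of $\mathcal M\setminus\{x\}$. If $h>0$ is small in terms of $n_1$, then Theorem 1.5 gives

$$\mathbb E_{\mathbb P_n}[\chi_{x,u}\Pi]\ge0,\qquad\mathbb E_{\mathbb P_n}[\chi_{x,u}^2\Pi]\le C_1\mathbb E_{\mathbb P_n}[\Pi],$$

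where $C_1$ depends on $n_1$ and $\lambda$. So each further factor increases the expectation by at most the factor $1+C_1h^2$. Since $\log(1-y+y^2)\ge-y-y^2$ for all real $y$, we obtain

$$\mathbb E_{\mathbb P_n}\exp\sum_{x\in\mathcal M}\big(-h\chi_{x,u}-h^2\chi_{x,u}^2-C_1h^2\big)\le1. \tag{4.2}$$

For $\theta=(\theta^+,\theta^-)$, let $\chi^\theta$ be obtained by replacing each $z^r_x$ with $e^{i\theta^r}z^r_x$. By gauge invariance, (4.2) also holds for $\chi^\theta$.

*Step* 3: *Choice of the phases.* Denote ergodic averages under $\mathbb Q$ by a bar, and put

$$S=\tfrac12\Big(\overline{|z^+|^2}-\overline{|z^-|^2}\Big)+s\bar\Delta,\qquad S_\theta'=\tfrac12\operatorname{Re}\Big[e^{2i\theta^+}\overline{(z^+)^2}-e^{2i\theta^-}\overline{(z^-)^2}\Big].$$

Since $\bar\Delta$ does not vanish almost surely, we can choose the sign of $s$ so that $2\delta_0:=\mathbb E_{\mathbb Q}S^2>0$.

The ergodic averages of the rotated variables $\mathsf A$ and $\mathsf B$ are $S'_\theta+S$ and $S'_\theta-S$. Their product is $(S'_\theta)^2-S^2$. For every realization there is a $\theta$ with $S'_\theta=0$. By the $L^2$ ergodic theorem, we can thus choose a finite set $\Theta$ of angles, and then $n_1$, such that

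$$\mathbb E_{\mathbb Q}\Big[\min_{\theta\in\Theta}\ (n_1n_2)^{-d}\sum_{x\in\{1,\dots,n_2\}^d}\ \sum_u\chi^\theta_{x,u}\Big]\le-\delta_0\qquad\text{for all large }n_2. \tag{4.3}$$

*Step* 4: *The contradiction.* Group the sites into boxes of side $n_2$, again up to a remainder of surface order. Let $V_n$ be the number of sites used. For each $u$, split the sites into two sets according to the parity of $\lfloor x_1/u_1\rfloor$. Within either set the pairs $\{x,x+u\}$ are disjoint.

Fix $\theta$, $u$ and a parity. Let $\mathsf W$ be the maximum, over all unions of boxes, of the exponent in (4.2) for $\chi^\theta$ and the corresponding sites. Then $\mathbb E_{\mathbb P_n}e^{\mathsf W}\le2^{V_n/n_2^d}$. The entropy inequality and (4.1) give

$$\mathbb E_{\mathbb Q_n}\mathsf W\le V_nn_2^{-d}\log2+o(V_n).$$

Bound $\mathsf W$ from below by taking the union of those boxes in which $\theta$ is the minimizer in (4.3), with ties broken in a fixed way. Sum over $\theta$, $u$ and the two parities. Divide by $n_1^dV_n$ and let $n\to\infty$. We obtain

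$$h\delta_0-C_2h^2\le2|\Theta|\,n_2^{-d}\log2,$$

where $C_2$ depends on neither $h$ nor $n_2$. This is false for small $h$ and large $n_2$. □

We now finish the proof of Theorem 1.1. The partial derivatives of $|\Lambda|^{-1}\log Z$ in $\alpha$ and $\beta$ are expectations of observables $O$. In the second case $w=-\partial_\beta w_\beta$, which is continuous in $\beta$ in the supremum norm by (1.1).

By the moment bounds and Proposition 4.1, these gradients are bounded and equicontinuous along our sequence of tori. By the Arzelà–Ascoli theorem, a subsequence of them converges locally uniformly. Hence the limit $(m\beta)^{d/2}\beta\,p(\beta,\alpha/\beta)$ of $|\Lambda|^{-1}\log Z$ is continuously differentiable. □

## 5. The occupation of the zero mode: Proof of Theorem 1.3.

We first derive a Lebowitz inequality, following Bricmont [7]. We then use it as Glimm and Jaffe did in [14].

In this section $x,y,c$ denote cells. Put $G(x,y)=\langle\psi^*(\mathbb 1_x)\psi(\mathbb 1_y)\rangle$. This kernel is real and symmetric, and $n_L=\sum_yG(x,y)$.

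Let $\mathsf u_4$ be the fourth cumulant of normally ordered products in one replica. Consider fields smeared over four arbitrary cells. Theorem 1.5 gives

$$0\le\langle{:}\phi^1\phi^2\phi^3\phi^4{:}\rangle=-\tfrac18\,\mathsf u_4(\mathsf q,\mathsf q,\mathsf p,\mathsf p).$$

The cumulant $\mathsf u_4(\mathsf q,\mathsf q,\mathsf q,\mathsf p)$ is invariant under gauge rotations. Differentiating in the angle yields

$$\mathsf u_4(\mathsf q,\mathsf q,\mathsf q,\mathsf q)=\mathsf u_4(\mathsf p,\mathsf q,\mathsf q,\mathsf p)+\mathsf u_4(\mathsf q,\mathsf p,\mathsf q,\mathsf p)+\mathsf u_4(\mathsf q,\mathsf q,\mathsf p,\mathsf p)\le0.$$

Consequently,

$$\langle{:}\phi^1_x\phi^2_y\phi^1_c\phi^2_c{:}\rangle=G(x,c)G(y,c)+\tfrac18\mathsf u_4(\mathsf q_x,\mathsf q_y,\mathsf q_c,\mathsf q_c)\le G(x,c)G(y,c). \tag{5.1}$$

Let $N_c^r$ be the number of particles of replica $r$ in $c$. The difference $N_c^+-N_c^-$ has the charge of $\phi^1_c\phi^2_c$. Apply Theorem 1.5 with $F_0=\phi^1_x\phi^2_y$, $F_1=\phi_c^1\phi_c^2$ and $P_1=\pm\varepsilon(N_c^+-N_c^-)$. Together with (5.1), this gives

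$$\big|\langle{:}\phi_x^1\phi_y^2(N_c^+-N_c^-){:}\rangle\big|\le\varepsilon^{-1}G(x,c)G(y,c).$$

Since the replicas are independent, the expectation on the left sums over $c$ to $\partial_\alpha G(x,y)-G(x,y)$. Summing over $y$ as well, we get

$$|\partial_\alpha n_L-n_L|\le\varepsilon^{-1}n_L^2,\qquad\text{that is,}\qquad\Big|\partial_\alpha\frac{e^\alpha}{n_L}\Big|\le\frac{e^{\alpha}}\varepsilon .$$

This is the Lipschitz bound of Theorem 1.3. It passes to the function $\liminf_Le^{\beta\mu}/n_L(\mu)$, which is positive exactly on the normal phase. The remaining two assertions follow. □

## REFERENCES

[1] ADAMS, S., BRU, J.-B. and KÖNIG, W. (2006). Large deviations for trapped interacting Brownian particles and paths. *Ann. Probab.* **34** 1370–1422.

[2] ADAMS, S., COLLEVECCHIO, A. and KÖNIG, W. (2011). A variational formula for the free energy of an interacting many-particle system. *Ann. Probab.* **39** 683–728.

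[3] AIZENMAN, M., DUMINIL-COPIN, H. and SIDORAVICIUS, V. (2015). Random currents and continuity of Ising model's spontaneous magnetization. *Comm. Math. Phys.* **334** 719–742.

[4] ANDERSEN, J. O. (2004). Theory of the weakly interacting Bose gas. *Rev. Modern Phys.* **76** 599–639.

[5] ANGELESCU, N. and NENCIU, G. (1973). On the independence of the thermodynamic limit on the boundary conditions in quantum statistical mechanics. *Comm. Math. Phys.* **29** 15–30.

[6] VAN DEN BERG, M., LEWIS, J. T. and PULÉ, J. V. (1988). The large deviation principle and some models of an interacting boson gas. *Comm. Math. Phys.* **118** 61–85.

[7] BRICMONT, J. (1977). The Gaussian inequality for multicomponent rotators. *J. Statist. Phys.* **17** 289–300.

[8] BROOKS, M., OLDENBURG, J. and SAINT AUBIN, D. (2026). Upper bound for the free energy of the dilute Bose gas around the critical temperature. arXiv:2612.40757.

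[9] COMBES, J. M. and THOMAS, L. (1973). Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* **34** 251–270.

[10] DEUCHERT, A., SEIRINGER, R. and YNGVASON, J. (2019). Bose–Einstein condensation in a dilute, trapped gas at positive temperature. *Comm. Math. Phys.* **368** 723–776.

[11] DUNLOP, F. (1976). Correlation inequalities for multicomponent rotators. *Comm. Math. Phys.* **49** 247–256.

[12] FRÖHLICH, J., KNOWLES, A., SCHLEIN, B. and SOHINGER, V. (2022). The mean-field limit of quantum Bose gases at positive temperature. *J. Amer. Math. Soc.* **35** 955–1030.

[13] GINIBRE, J. (1971). Some applications of functional integration in statistical mechanics. In *Statistical Mechanics and Quantum Field Theory* (C. DeWitt and R. Stora, eds.) 327–427. Gordon and Breach, New York.

[14] GLIMM, J. and JAFFE, A. (1974). $\varphi^4_2$ quantum field model in the single-phase region: Differentiability of the mass and bounds on critical exponents. *Phys. Rev. D* **10** 536–539.

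[15] GRUBER, C. and KUNZ, H. (1971). General properties of polymer systems. *Comm. Math. Phys.* **22** 133–161.

[16] KÖNIG, W. (2026). The free energy of the interacting Bose gas: A variational description with loops and interlacements. arXiv:2604.14318.

[17] LEWIN, M., NAM, P. T. and ROUGERIE, N. (2021). Classical field theory limit of many-body quantum Gibbs states in 2D and 3D. *Invent. Math.* **224** 315–444.

[18] LINDBLAD, G. (1975). Completely positive maps and entropy inequalities. *Comm. Math. Phys.* **40** 147–151.

[19] MIYAO, T. (2015). Quantum Griffiths inequalities. arXiv:1507.05355.

[20] MONROE, J. L. (1975). Correlation inequalities for two-dimensional vector spin systems. *J. Math. Phys.* **16** 1809–1812.

[21] NAM, P. T., NGUYEN, T. T., STUHL, I. and SUHOV, Y. (2026). A refined upper bound on the critical temperature for dilute Bose gases. arXiv:2611.21916.

[22] OLIVARES-QUIROZ, L. and ROMERO-ROCHÍN, V. (2010). On the order of BEC transition in weakly interacting gases predicted by mean-field theory. arXiv:1012.0239.

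[23] OPENAI (2026). Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprint, github.com/openai/math.

[24] PENROSE, O. (1967). Convergence of fugacity expansions for classical systems. In *Statistical Mechanics: Foundations and Applications* (T. A. Bak, ed.) 101–109. Benjamin, New York.

[25] PROKOF'EV, N., RUEBENACKER, O. and SVISTUNOV, B. (2004). Weakly interacting Bose gas in the vicinity of the critical point. arXiv:cond-mat/0401002.

[26] RUELLE, D. (1969). *Statistical Mechanics: Rigorous Results*. Benjamin, New York.

[27] RUELLE, D. (1970). Superstable interactions in classical statistical mechanics. *Comm. Math. Phys.* **18** 127–159.

[28] SEIRINGER, R. (2008). Free energy of a dilute Bose gas: Lower bound. *Comm. Math. Phys.* **279** 595–636.

[29] YIN, J. (2010). Free energies of dilute Bose gases: Upper bound. *J. Stat. Phys.* **141** 683–726.
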